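\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ee}{\mathbf e}
\newcommand{\qq}{\mathfrak q}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}
\title[Necklace equilibria]{Necklace equilibria of charged conducting drops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Rayleigh's equilibrium problem for a perfectly conducting liquid drop $\Omega\subset\R^3$ of charge $Q$,
\[
H=\lambda+\frac{Q^2}{8\pi\capa(\Omega)^2}\,|\nabla h|^2\quad\text{on }\partial\Omega,
\]
where $H$ is the mean curvature and $h$ is the capacitary potential. We prove that for \textbf{every} charge and every volume there are infinitely many smooth solutions diffeomorphic to a ball. They are chains of $n$ almost round beads. Such a chain exists whenever $Q^2/|\Omega|\le c\,n/\log n$, and this order is optimal for chains with nonnegative pressure. We also find the continuum limit of the charge distribution and the asymptotic radius of the necks.
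\end{abstract}

\maketitle

\section{Introduction and statement of main results}

\subsection{Introduction and main results}
This paper is concerned with the free boundary problem
\begin{equation}\label{p}
\left\{\begin{array}{l}
\Delta h=0\quad\text{in }\R^3\setminus\overline\Omega,\\[2pt]
h=1\quad\text{on }\partial\Omega,\qquad h(x)\to0\quad\text{as }|x|\to\infty,\\[2pt]
H=\lambda+\dfrac{Q^2}{8\pi\capa(\Omega)^2}\,|\nabla h|^2\quad\text{on }\partial\Omega .
\end{array}\right.
\end{equation}
The unknowns are a smooth bounded domain $\Omega\subset\R^3$ with connected boundary and a constant $\lambda$, the pressure. The charge $Q>0$ and the volume $|\Omega|$ are prescribed. Here $H$ is the sum of the principal curvatures, equal to $2$ on the unit sphere, and $\capa(\Omega)=\frac1{4\pi}\int_{\partial\Omega}|\nabla h|\,dS$.

Problem \eqref{p} goes back to Rayleigh \cite{R}. It describes an isolated conducting drop in which surface tension balances electrostatic repulsion. Its solutions are the critical points, at fixed volume, of
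\begin{equation}\label{energy}
\mathcal E(\Omega)=|\partial\Omega|+\frac{Q^2}{2\capa(\Omega)} .
\end{equation}
The problem is invariant under $(\Omega,Q,\lambda)\mapsto(t\Omega,t^{3/2}Q,\lambda/t)$. Its only parameter is therefore the \emph{fissility}
\[
X=\frac{Q^2}{12|\Omega|}.
\]
Balls are solutions for every $X$. Rayleigh found that they become linearly unstable at $X=1$, the \emph{Rayleigh limit}.

Fontelos and Friedman \cite{FF} proved that branches of non-spherical solutions bifurcate from the ball at a sequence of charges. In our normalization these are $X=(l+2)/4$, $l\ge2$. The branches are local: they consist of perturbations of the ball, with $X$ near these values. Multi-lobed families were followed numerically by Basaran and Scriven \cite{BS}.

Minimization does not give further solutions. Goldman, Novaga and Ruffini \cite{GNR} showed that \eqref{energy} has no minimizer for any $Q>0$, and Muratov and Novaga \cite{MN} showed that the ball is not even a local minimizer among smooth perturbations of small amplitude. On the other hand, among sets satisfying a uniform ball condition the ball is the only minimizer when $Q$ is small \cite{GNR}. We refer to \cite{GR} for a survey.

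More is known for Gamow's model, where the charge is spread uniformly over the volume. Del Pino, Musso and Zuniga \cite{DMZ} constructed tori of large volume modelled on Delaunay surfaces. Del Pino, Frank and Musso \cite{DFM} constructed, for small volume, two spheres joined by a catenoidal neck; this is the result closest to ours. See also \cite{ADM} for a flux identity in that model. For a conductor the charge distribution is itself unknown, and the electric pressure depends on the normal derivative of a harmonic function on the surface being constructed.

These results leave open the following basic question.

\medskip
\emph{For which charges does \eqref{p} have a solution other than the ball, and how many solutions are there?}
\medskip

When $Q=0$ there is only the ball, by Alexandrov's theorem. We show that the answer is entirely different for every $Q>0$, however far below or above the Rayleigh limit.

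\begin{theorem}\label{t1}
For every $Q>0$ and $V>0$, problem \eqref{p} has infinitely many pairwise non-congruent solutions of volume $V$. They are smooth, axially symmetric and diffeomorphic to a ball.
\end{theorem}

\begin{remark}
In particular the Rayleigh limit is not a bound for the existence of non-spherical equilibria, and Alexandrov's theorem does not extend to small charges. This is consistent with \cite{GNR}, because the necks of our solutions shrink as $Q\to0$. We make no claim about stability.
\end{remark}

\subsection{Description of the construction}
For $x\in\R^3$ let $z=x_3$, let $r$ be the distance to the $z$-axis, and put $\ee=(0,0,1)$. An \emph{$n$-necklace} is a domain
\[
\Omega=\{0<z<\Lambda,\ r<f(z)\}
\]
of the following kind. The function $f$ is continuous, positive on $(0,\Lambda)$ and zero at the end points. There are points
\[
0=z_0<c_1<z_1<\dots<c_n<z_n=\Lambda
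\]
such that $f$ increases strictly on each $[z_{j-1},c_j]$ and decreases strictly on each $[c_j,z_j]$. We call $\Omega_j=\Omega\cap\{z_{j-1}<z<z_j\}$ the \emph{beads} and $a_j=f(z_j)$, $1\le j\le n-1$, the \emph{neck radii}. We write $d_j=\min\{j,n+1-j\}$.

Throughout the paper $C$ and $c$ are positive absolute constants, and $A\asymp B$ means $cB\le A\le CB$. Theorem \ref{t1} will be deduced from the following statement.

\begin{theorem}\label{t2}
There is $\tau_0>0$ with the following property. Let $n\ge2$ and $X>0$ satisfy
\begin{equation}\label{tau}
\tau:=\frac{X\log n}{n}\le\tau_0 .
\end{equation}
Then \eqref{p} has a smooth solution with fissility $X$ and $\lambda=2$ which is an $n$-necklace, symmetric under $z\mapsto\Lambda-z$. Moreover:
\begin{itemize}
\item[(i)] $B(c_j\ee,1-\eta)\subset\Omega_j\subset B(c_j\ee,1+\eta)$ for all $j$, where $\eta\to0$ as $\tau\to0$, uniformly in $n$;
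\item[(ii)] $a_j\asymp\tau$ for $1\le j\le n-1$;
\item[(iii)] the fraction of the total charge carried by the $j$-th bead is comparable to
\[
\frac1n\Big(\frac{\log n}{\log(2+d_j)}\Big)^{1/2}.
\]
\end{itemize}
\end{theorem}

Although the charge is far from uniform, the necks away from the two ends are asymptotically equal.

\begin{theorem}\label{t3}
For the solutions constructed in Theorem \ref{t2},
\[
a_j=(2+o(1))\,\frac{X\log n}{n}\qquad\text{as }\tau\to0\text{ and }d_j\to\infty .
\]
\end{theorem}

\begin{remark}
The order $n/\log n$ in \eqref{tau} cannot be improved for solutions with $\lambda\ge0$. Differentiating \eqref{energy} along dilations gives, for any solution,
\[
2|\partial\Omega|-\frac{Q^2}{2\capa(\Omega)}=3\lambda|\Omega| .
\]
Hence $X\le|\partial\Omega|\capa(\Omega)/(3|\Omega|)$ if $\lambda\ge0$. Consider an $n$-necklace whose beads each lie between two balls centred on the axis, of radii $1/2$ and $2$. It has $|\partial\Omega|\le Cn$ and $|\Omega|\ge cn$. It lies in a prolate spheroid with semi-axes $Cn$ and $C$, so $\capa(\Omega)\le Cn/\log n$. Thus $X\le Cn/\log n$.
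\end{remark}

\begin{remark}
Gluing spheres by small necks whose sizes are fixed by a balance of forces is due to Kapouleas \cite{K}, and the flux used below is that of Korevaar, Kusner and Solomon \cite{KKS}. Chains with free ends, balanced by the ambient curvature, were constructed by Butscher and Mazzeo \cite{BM}. For chains of spikes, Ao, Chan and Wei \cite{ACW} sum the balancing equations along the chain and compare them with a continuum limit. We also work with the accumulated force, but we use it to parametrize the surface exactly, so that no linearized operator has to be inverted. Necklace shapes of charged matter appear in the physics literature, see \cite{KK}.
\end{remark}

\subsection{Sketch of the proof of Theorem \ref{t2}}
Let $\nu=(\nu_r,\nu_z)$ be the outer normal of a surface of revolution, and define its flux $F$ by
\begin{equation}\label{flux}
r\nu_r=r^2+F .
\end{equation}
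Delaunay surfaces with $H=2$ have constant flux. In general, the last equation in \eqref{p} with $\lambda=2$ reads
\[
dF=\mu|\nabla h|^2\,r\,dr,\qquad \mu=\frac{3X|\Omega|}{2\pi\capa(\Omega)^2}.
\]
We take $F$ as the unknown. Every small $F$ that vanishes at the two ends and is positive in between determines an embedded necklace by one quadrature. The electric field of this necklace determines a new flux. The new flux is a multiple of the Coulomb force between the parts of the necklace on the two sides of a cross-section. So it vanishes at the ends and is positive in between, and we can look for a fixed point.

The difficulty is to estimate the field uniformly in $n$ and in the size of the necks. The charge per bead grows by a factor $\sqrt{\log n}$ from the middle of the chain to its ends, and near a neck two sheets of the surface almost touch. We handle the first point with an explicit continuum charge density, and the second with a conical barrier.

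Section \ref{s2} constructs the necklace of a given flux. Section \ref{s3} estimates its electric field, and Section \ref{s4} the resulting force. Theorems \ref{t1} and \ref{t2} are proved in Section \ref{s5}, and Theorem \ref{t3} in Section \ref{s6}. Some elementary integrals are evaluated in the appendix.

\section{Technical analysis}\label{s2}

Fix $n\ge2$. For $0<\delta\le1/100$ let $\mathcal F_\delta$ be the set of Lipschitz functions $F$ on $[0,2n]$ such that
\[
\begin{gathered}
0\le F\le\delta,\qquad |F'|\le\delta,\qquad F(0)=F(2n)=0,\\
F(2j)>0\quad\text{for }1\le j\le n-1.
\end{gathered}
\]
Given $F\in\mathcal F_\delta$, put
\[
\rho_m=\tfrac12\Big(1-(-1)^m\sqrt{1-4F(m)}\Big),\qquad m=0,\dots,2n .
\]
Then $\rho_m-\rho_m^2=F(m)$, and
\begin{equation}\label{roots}
F(m)\le\rho_m\le2F(m)\ \ (m\text{ even}),\qquad 1-2\delta\le\rho_m\le1\ \ (m\text{ odd}).
\end{equation}
Let $s(t)$ be the piecewise linear function with $s(m)=\rho_m^2$, so that $1-4\delta\le|s'|\le1$. Define
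\[
r=\sqrt s,\qquad k=r+\frac Fr,\qquad p=\frac{2F'}{s'} .
\]
Note that $|p|\le3\delta$, that $k\ge r$, and that $k(m)=1$ for $0<m<2n$.

On each interval $[m-1,m]$, which we call an \emph{arc}, we may use $r\in[a,b]$ as the variable. Here $a\le2\delta$ and $b\ge1-2\delta$, and $a=0$ exactly on the two \emph{end arcs}. We have $dF/dr=pr$. Therefore
\begin{equation}\label{arc}
\frac{d(rk)}{dr}=(2+p)r,\qquad 0\le F\le a+2\delta r^2 .
\end{equation}
The function $g=r(1-k)=r-r^2-F$ vanishes at $a$ and $b$, and $dg/dr=1-(2+p)r$. This derivative lies in $[\frac14,1]$ for $r\le\frac13$ and in $[-2,-\frac14]$ for $r\ge\frac23$. Also $g\ge\frac29-\delta$ on $[\frac13,\frac23]$. Hence
\begin{equation}\label{g}
g\asymp(r-a)(b-r).
\end{equation}
In particular $0<k<1$ inside each arc. We define
\[
z(t)=\int_0^t\frac{k}{\sqrt{1-k^2}}\,|r'|\,dt .
\]
Since $k/\sqrt{1-k^2}\le\sqrt{r/g}$, estimate \eqref{g} gives
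\begin{equation}\label{zbound}
\Big|\frac{dz}{dr}\Big|\le\frac{C}{\sqrt{(r-a)(b-r)}},\qquad 0<z'(t)\le\frac{C}{\sqrt{\operatorname{dist}(t,\mathbb Z)}} .
\end{equation}
So $(r(t),z(t))$ is the profile $r=f(z)$ of an $n$-necklace $\Omega=\Omega_F\subset\{r<1\}$, with
\[
z_j=z(2j),\qquad c_j=z(2j-1),\qquad a_j=\rho_{2j}.
\]
We write $\Sigma=\partial\Omega$ and $\Sigma_j=\Sigma\cap\{z_{j-1}\le z\le z_j\}$.

The outer normal has $\nu_r=k$, which is \eqref{flux}. It is continuous at the junctions of the arcs, where $k=1$, and at the poles, where $k\to0$ by \eqref{arc}. Almost everywhere, the principal curvatures are $k/r$ and
\begin{equation}\label{kappa}
\kappa=\frac{d\nu_z}{dz}=\frac{dk}{dr}=1+p-\frac F{r^2}.
\end{equation}
Consequently
\begin{equation}\label{H}
H=2+p,\qquad 1-5\delta-\frac a{r^2}\le\kappa\le2 .
\end{equation}
Thus $\Sigma$ is a closed embedded surface of class $C^{1,1}$.

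\begin{lemma}\label{geo}
Let $F\in\mathcal F_\delta$.
\begin{itemize}
\item[(a)] $B(c_j\ee,1-\eta)\subset\Omega_j\subset B(c_j\ee,1+\eta)$, where $\eta=\eta(\delta)\to0$ as $\delta\to0$, independently of $n$ and $F$.
\item[(b)] At each $x\in\Sigma$ there is an interior tangent ball of radius $r(x)/2$, and one of radius $1/4$ if $x$ lies on an end arc. There is an exterior tangent ball of radius $\min_ja_j$.
\item[(c)] If $1\le j\le n-1$, $c_j\le z\le c_{j+1}$ and $f(z)\le1/10$, then $|z-z_j|\le f(z)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) As $\delta\to0$ we have $a\to0$, $b\to1$ and $|dz/dr|\to r/\sqrt{1-r^2}$ uniformly on compact subsets of $(0,1)$. The convergence is uniform in $n$, $F$ and the arc. By \eqref{zbound} the functions $|dz/dr|$ are uniformly integrable. Hence each arc of $\Sigma_j$ is uniformly close to a quarter of the unit circle centred at $(0,c_j)$.

(b) By continuity we may assume that $x$ is not a pole. Let $\rho\le\min\{\frac12,\frac r{2k}\}$ at $x$. In the meridian plane consider the disc of radius $\rho$ tangent to the profile at $x$ from below. Its centre $(r_*,z_*)$ has $r_*=r-\rho k>0$. Let $\phi(z)$ be its upper semicircle.

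Along the graph of $\phi$ we have $d\nu_z/dz=1/\rho\ge2$, while along the profile $d\nu_z/dz\le2$. The slope is a decreasing function of $\nu_z$. Integrating from $x$ in both directions, we obtain $f\ge\phi$ wherever both are defined. As $\phi\ge r_*>0$, the domain of $\phi$ lies inside $(0,\Lambda)$.

Every point of the corresponding ball in $\R^3$ has cylindrical coordinates in the disc. So the ball lies in $\Omega$. The stated radii are admissible because $k,r\le1$, and $k\le2r$ on the end arcs. The exterior ball is obtained in the same way, using a lower semicircle and the bound $\kappa\ge-1/\min_ja_j$ from \eqref{H}.

(c) Let $a=a_j\le r\le1/10$. By \eqref{arc}, $a\le rk\le a+\frac98(r^2-a^2)$. Also $g\ge\frac34(r-a)$. Hence
\[
\Big|\frac{dz}{dr}\Big|=\frac{rk}{\sqrt{g\,(r+rk)}}\le\frac2{\sqrt3}\Big(\frac a{\sqrt{r^2-a^2}}+\frac98r\Big).
\]
Since $a\log(2r/a)\le2r/e$, integration gives
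\[
|z-z_j|\le\frac2{\sqrt3}\Big(a\log\frac{2r}a+\frac9{16}r^2\Big)\le\frac2{\sqrt3}\Big(\frac2e+\frac9{160}\Big)r<r .\qedhere
\]
\end{proof}

We now fix $\delta_0\le1/100$ so that $\eta(\delta_0)\le1/100$. In Sections \ref{s3} and \ref{s4}, $F$ is an arbitrary element of $\mathcal F_{\delta_0}$. We record some consequences of Lemma \ref{geo}(a):
\begin{itemize}
\item each bead has length between $1.98$ and $2.02$, and $|\Sigma_j|\le C$ because the arcs are monotone;
\item on $|z-c_j|\le1/2$ we have $f\ge4/5$, hence $|f'|\le1$, and $f$ is concave there by \eqref{H};
\item a point of $\Sigma_j$ with $r\le1/2$ has $|z-c_j|\ge4/5$.
\end{itemize}

\section{The electric field of a necklace}\label{s3}

Let $h$ be the capacitary potential of $\Omega$, extended by $1$ inside $\Omega$. Since $\Sigma$ is $C^{1,1}$, $h$ is $C^{1,\alpha}$ up to $\Sigma$ from outside for every $\alpha<1$, see \cite[Section 8.11]{GT}. We put
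\[
v=1-h,\qquad \sigma=\frac{|\nabla h|}{4\pi}\Big|_\Sigma,\qquad d\qq=\sigma\,dS .
\]
Then $h(x)=\int|x-y|^{-1}d\qq(y)$ and $\qq(\Sigma)=\capa(\Omega)$.

For $y\in[0,\Lambda]$ define
\[
D(y)=\min\{y,\Lambda-y\},\qquad \ell(y)=\log(e+D(y)),\qquad \omega=\ell^{-1/2},
\]
and
\[
L=\ell(\Lambda/2),\qquad \theta(y)=\frac{\omega(y)}{2\sqrt L},\qquad\theta_j=\theta(c_j).
\]
The function $\theta$ is the continuum limit of the charge per unit length. Its value at the ends is of order $(\log n)^{-1/2}$. This is the order of the probability that a random walk in $\mathbb Z^3$ avoids a half-line up to distance $n$, see \cite[Section 2.4]{La}.

We have $L\asymp\log n$ and $\theta_j\asymp(L\log(2+d_j))^{-1/2}$. Also $\theta(y)\asymp\theta(y')$ when $|y-y'|\le C$. Since $\ell(y)\ge\ell(z)/2$ when $D(y)\ge\sqrt{e+D(z)}$,
\begin{equation}\label{slow}
\omega\le\sqrt2\,\omega(z)\quad\text{outside a set of measure at most }2\sqrt{e+D(z)} .
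\end{equation}
As $\omega\le1$ everywhere, it follows that
\begin{equation}\label{mean}
\int_0^z\omega\le C(1+z)\,\omega(z)\qquad(0\le z\le\Lambda/2).
\end{equation}
For $\beta\in\{1,3\}$ and $R\ge1$ let
\[
P_\beta(z,R)=\int_0^\Lambda\frac{\omega(y)^\beta\,dy}{\sqrt{R^2+(y-z)^2}} .
\]
The next lemma is proved in the appendix.

\begin{lemma}\label{int}
For $z\in[0,\Lambda]$ the following hold.
\begin{itemize}
\item[(a)] $P_1(z,1)=2\sqrt L+O(\omega(z))$ and $P_3(z,1)\asymp\omega(z)$.
\item[(b)] $\displaystyle\int_0^\Lambda\frac{\omega(y)\,dy}{1+(y-z)^2}\le C\omega(z)$.
\item[(c)] If $1\le R\le\Lambda/2$, then $\displaystyle P_1(z,1)-P_1(z,R)\ge\frac{\log R-1}{\sqrt{1+\log(1+R)}}\,\omega(z)$.
\item[(d)] If $1\le R\le D(z)/2$, then $P_1(z,1)-P_1(z,R)=(2\log R+O(1))\,\omega(z)$.
\end{itemize}
\end{lemma}

Since $v$ is axially symmetric, we also write it as $v(r,z)$.

\begin{lemma}\label{pot}
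Let $z\in[0,\Lambda]$. Then
\begin{equation}\label{near}
0\le v(x)\le C\theta(z)\qquad\text{if }|x-z\ee|\le3,
\end{equation}
and, uniformly in $R\ge1$,
\begin{equation}\label{far}
v(R,z)=\frac{P_1(z,1)-P_1(z,R)}{2\sqrt L}+O(\theta(z)).
\end{equation}
Moreover, as $n\to\infty$,
\begin{equation}\label{cap}
\capa(\Omega)=(1+o(1))\frac{\Lambda}{2L}.
\end{equation}
\end{lemma}

\begin{proof}
We move the density $\omega^\beta$ on each bead to the centre of that bead, and set
\[
U_\beta(x)=\sum_{i=1}^n\frac1{|x-c_i\ee|}\int_{z_{i-1}}^{z_i}\omega^\beta .
\]
These functions are harmonic outside $\Omega$ and vanish at infinity.

Let $x\notin\Omega$, $|x-z\ee|\le3$ and $y\in[z_{i-1},z_i]$. The numbers $|x-c_i\ee|$ and $\sqrt{1+(y-z)^2}$ are at least $1/2$ and differ by at most $C$. So they are comparable, and their reciprocals differ by at most $C/(1+(y-z)^2)$. Lemma \ref{int}(a),(b) gives
\begin{equation}\label{U}
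U_1(x)=2\sqrt L+O(\omega(z)),\qquad U_3(x)\asymp\omega(z).
\end{equation}
The same comparison at a point $x$ with coordinates $(R,z)$, $R\ge1$, gives
\begin{equation}\label{UR}
U_1(x)=P_1(z,R)+O(\omega(z)),\qquad 0\le U_3(x)\le C\omega(z),
\end{equation}
with constants independent of $R$.

By \eqref{U} there is an absolute constant $A$ such that
\[
h^\pm=\frac{U_1\pm AU_3}{2\sqrt L}
\]
satisfy $h^-\le1\le h^+$ on $\Sigma$. The maximum principle yields $h^-\le h\le h^+$ outside $\Omega$. Now \eqref{near} follows from \eqref{U}, and \eqref{far} follows from \eqref{UR} and Lemma \ref{int}(a).

Letting $|x|\to\infty$, we also get
\[
\Big|2\sqrt L\,\capa(\Omega)-\int_0^\Lambda\omega\Big|\le A\int_0^\Lambda\omega^3 .
\]
As $n\to\infty$, $\omega=(1+o(1))L^{-1/2}$ outside the set $\{D\le\Lambda/L^2\}$, which has measure at most $2\Lambda/L^2$. This proves \eqref{cap}.
\end{proof}

The following estimate does not depend on the size of the necks.

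\begin{proposition}\label{field}
We have $\sigma\le C\theta_j$ on $\Sigma_j$, and $\sigma\ge c\theta_j$ on the band $\Sigma\cap\{|z-c_j|\le1/4\}$. Consequently
\begin{equation}\label{charge}
\qq(\Sigma_j)\asymp\theta_j,\qquad\capa(\Omega)\asymp\frac nL .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: decay in the necks.} Let $1\le i\le n-1$. We claim that
\begin{equation}\label{neck}
v\le C\theta_i\,r\qquad\text{in }\{c_i<z<c_{i+1},\ r\le1\}.
\end{equation}
For $r\ge1/10$ this is \eqref{near}. It remains to consider
\[
N=\{c_i<z<c_{i+1},\ f(z)<r<1/10\}.
\]
The boundary of $N$ lies in $\Sigma\cup\{r=1/10\}$. Put $\zeta=z-z_i$. By Lemma \ref{geo}(c), $|\zeta|\le r$ in $N$. The function
\[
w=\sqrt{r^2+\zeta^2}-\zeta\arsinh(\zeta/r)
\]
is harmonic for $r>0$, because $rw_r=\sqrt{r^2+\zeta^2}$ and $w_{\zeta\zeta}=-1/\sqrt{r^2+\zeta^2}$. It decreases in $|\zeta|$, and $\sqrt2-\arsinh1>1/2$. So $r/2\le w\le r$ for $|\zeta|\le r$. By \eqref{near}, $v\le C\theta_iw$ on $\partial N$, hence in $N$. This proves \eqref{neck}.

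\emph{Step 2: the upper bound.} Suppose that $B(y,\rho)\subset\Omega$ is tangent to $\Sigma$ at $x$, and that $v\le M$ in $B(x,3\rho)$. Comparing $v$ with $2M(1-\rho/|\cdot-y|)$ in $B(y,2\rho)\setminus\overline\Omega$, we get
\[
|\nabla h(x)|\le2M/\rho .
\]
Let $x\in\Sigma_j$. If $r(x)\ge1/4$, or if $x$ is on an end arc, we take $\rho=1/8$ and $M=C\theta_j$, by Lemma \ref{geo}(b) and \eqref{near}. Otherwise we take $\rho=r(x)/4$. Then $B(x,3\rho)$ lies in the region in \eqref{neck} with $i=j-1$ or $i=j$, so we may take $M=C\theta_jr(x)$. In both cases $|\nabla h(x)|\le C\theta_j$.

\emph{Step 3: the lower bound.} By \eqref{far} and Lemma \ref{int}(c), there is an absolute constant $R_0\ge2$ such that $v(R_0,c_j)\ge\theta_j$ whenever $\Lambda\ge2R_0$. If $\Lambda<2R_0$, then $\Omega\subset B(c_j\ee,2R_0+1)$, and comparison with this ball gives $v(4R_0+2,c_j)\ge1/2\ge\theta_j$.

Let $x\in\Sigma$ with $|x_3-c_j|\le1/4$. The part of $\Omega$ in the slab $|z-c_j|\le1/2$ is convex. Hence the ball $B(x+\nu/8,1/8)$ and its translates away from the axis lie outside $\Omega$. A Harnack chain of bounded length gives $v\ge c\theta_j$ in $B(x+\nu/8,1/16)$. Comparison with a radial harmonic function in the annulus between these two balls gives $|\nabla h(x)|\ge c\theta_j$.

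Finally, $\sum_j\theta_j\asymp n/L$ by \eqref{mean} and $\omega\ge L^{-1/2}$. This gives \eqref{charge}.
\end{proof}

\section{The reduced problem}\label{s4}

The axial Coulomb force between the two parts of the necklace separated by the plane $z=\zeta$ is
\[
G(\zeta)=\iint_{x_3<\zeta<y_3}\frac{y_3-x_3}{|x-y|^3}\,d\qq(x)\,d\qq(y).
\]
Clearly $G\ge0$ and $G(0)=G(\Lambda)=0$.

\begin{lemma}\label{force}
For $0\le t\le2n$,
\[
G(z(t))=\frac18\int_0^t|\nabla h|^2\,s'\,dt,
\]
where $\nabla h$ is evaluated along the profile. In particular,
\begin{equation}\label{lip}
\Big|\frac d{dt}G(z(t))\Big|\le C\theta_j^2\le\frac CL\qquad\text{for a.e. }t\in[2j-2,2j].
\end{equation}
\end{lemma}

\begin{proof}
The field $-\nabla h$ has limit $4\pi\sigma\nu$ on $\Sigma$ from outside and $0$ from inside. The surface is $C^{1,1}$ and $\sigma$ is H\"older continuous. So the classical jump relation for the gradient of a single layer potential \cite[Chapter II]{Gu} applies, and gives
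\[
\int_{|x-y|>\varepsilon}\frac{x-y}{|x-y|^3}\,d\qq(y)\longrightarrow2\pi\sigma(x)\nu(x)\qquad(\varepsilon\to0),
\]
boundedly in $x\in\Sigma$. Take the scalar product with $-\ee$ and integrate over $\{x_3<\zeta\}$ with respect to $\qq$. The pairs with $y_3<\zeta$ cancel by antisymmetry. On the other pairs the integrand is nonnegative, so monotone convergence gives
\[
G(\zeta)=-2\pi\int_{\Sigma\cap\{z<\zeta\}}\sigma^2\nu_z\,dS .
\]
After integration in the angle, $-\nu_z\,dS$ becomes $2\pi r\,dr=\pi s'\,dt$. This proves the identity, and \eqref{lip} follows from Proposition \ref{field}.
\end{proof}

\begin{proposition}\label{tension}
We have $G\le C/L$ on $[0,\Lambda]$, and $G(z_j)\ge c/L$ for $1\le j\le n-1$.
\end{proposition}

\begin{proof}
By \eqref{lip} it suffices to prove the upper bound at $\zeta=c_j$. Reflecting if necessary, we assume $j\le(n+1)/2$.

Consider first the pairs $(x,y)$ with both points in the slab $|z-c_j|\le1/2$. There $\Sigma$ is uniformly bi-Lipschitz to a piece of a round cylinder, on which $|x-y|^{-2}$ is integrable over $\{x_3<c_j<y_3\}$. These pairs contribute at most $C\theta_j^2$.

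Any other pair has $x\in\Sigma_i$ and $y\in\Sigma_l$ with $i\le j\le l$, and $|x-y|\ge c(1+l-i)$. Therefore
\begin{equation}\label{sum}
G(c_j)\le C\sum_{i\le j\le l}\frac{\theta_i\theta_l}{(1+l-i)^2}.
\end{equation}
For the terms with $l-i\ge\varepsilon j$, where $0<\varepsilon\le1/2$, we use $\theta_l\le L^{-1/2}$ and \eqref{mean}. Their sum is at most
\begin{equation}\label{tail}
\frac{C}{\varepsilon j\sqrt L}\sum_{i\le j}\theta_i\le\frac{C\theta_j}{\varepsilon\sqrt L}\le\frac{C\omega(c_j)}{\varepsilon L}.
\end{equation}
Take $\varepsilon=1/2$. In the remaining terms $j/2<i\le l<3j/2$, so $\theta_i,\theta_l\le C\theta_j$. At most $d+1$ of them have $l-i=d$. Their sum is at most $C\theta_j^2\log(2+j)\le C/L$.

For the lower bound assume $j\le n/2$. Keep only the pairs lying in the bands of Proposition \ref{field} on beads $i$ and $l$, with $i\le j<l\le2j$. Each such band has charge at least $c\theta_j$, and the kernel is at least $c(l-i)^{-2}$. For $1\le d\le j$ there are $d$ choices of $(i,l)$ with $l-i=d$. Hence
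\[
G(z_j)\ge c\theta_j^2\sum_{d=1}^j\frac1d\ge\frac cL .\qedhere
\]
\end{proof}

Given $X>0$, we define for $F\in\mathcal F_{\delta_0}$
\begin{equation}\label{T}
\mu_F=\frac{3X|\Omega_F|}{2\pi\capa(\Omega_F)^2},\qquad (TF)(t)=4\mu_F\,G(z(t)).
\end{equation}
By Lemma \ref{force},
\[
(TF)'=\tfrac12\,\mu_F|\nabla h|^2s' .
\]
If $TF=F$, then $p=\mu_F|\nabla h|^2$, and \eqref{H} becomes
\begin{equation}\label{EL}
H=2+\mu_F|\nabla h|^2\qquad\text{a.e. on }\Sigma .
\end{equation}
This is the last equation of \eqref{p} with $\lambda=2$ and $Q^2=12X|\Omega|$. Thus \eqref{p} is reduced to the equation $TF=F$.

\section{Solving the reduced problem}\label{s5}

Let $\tau=X\log n/n$. Since $|\Omega_F|\asymp n$, \eqref{charge} gives $\mu_F/L\asymp\tau$. By \eqref{lip} and Proposition \ref{tension}, there are absolute constants $c_*,C_*>0$ such that, for every $F\in\mathcal F_{\delta_0}$, the function $\Phi=TF$ satisfies
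\begin{equation}\label{K}
\begin{gathered}
0\le\Phi\le C_*\tau,\qquad|\Phi'|\le C_*\tau,\qquad\Phi(0)=\Phi(2n)=0,\\
\Phi(2j)\ge c_*\tau\quad\text{for }1\le j\le n-1 .
\end{gathered}
\end{equation}
We put $\tau_0=\delta_0/C_*$ and assume $\tau\le\tau_0$.

Let $\mathcal K$ be the set of Lipschitz functions $\Phi$ that satisfy \eqref{K} and $\Phi(2n-t)=\Phi(t)$. It is a compact convex subset of $C([0,2n])$, and
\[
\mathcal K\subset\mathcal F_{C_*\tau}\subset\mathcal F_{\delta_0}.
\]
If $F$ is symmetric about $t=n$, then $\Omega_F$ is symmetric under $z\mapsto\Lambda-z$, and $TF$ is symmetric too. Thus $T(\mathcal K)\subset\mathcal K$. The set $\mathcal K$ is not empty, because it contains $TF$ for $F=\delta_0\min\{t,1,2n-t\}$.

\begin{lemma}\label{cont}
The map $T:\mathcal K\to\mathcal K$ is continuous.
\end{lemma}

\begin{proof}
Here $n$ and $\tau$ are fixed. Let $F_i\to F$ uniformly in $\mathcal K$, and mark the objects associated with $F_i$ by the index $i$. Then $s_i'\to s'$ and $r_i\to r$ uniformly, and $k_i\to k$ pointwise. By \eqref{zbound} and dominated convergence, $z_i(t)\to z(t)$ uniformly. In particular the surfaces converge in the Hausdorff distance, and the volumes converge.

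All necks have radius at least $c_*\tau$. By Lemma \ref{geo}(b) the surfaces satisfy interior and exterior ball conditions with a common radius, so they are uniformly of class $C^{1,1}$. The boundary estimates of \cite[Section 8.11]{GT} bound $h_i$ in $C^{1,1/2}$ up to the boundary, uniformly in $i$. The functions $h_i$ are therefore uniformly Lipschitz on $\R^3$, and they decay uniformly at infinity.

Any uniform limit of a subsequence equals $1$ on $\overline{\Omega}_F$, is harmonic outside, and vanishes at infinity. So it is $h$. Hence $h_i\to h$ uniformly, the capacities converge, and $\nabla h_i\to\nabla h$ locally uniformly outside $\overline\Omega_F$.

Now evaluate the gradients at a small fixed distance from the surfaces along the normals, and use the uniform H\"older bound. This gives
\[
|\nabla h_i|(r_i(t),z_i(t))\to|\nabla h|(r(t),z(t))\qquad\text{for every }t.
\]
By Lemma \ref{force} and dominated convergence, $TF_i\to TF$ uniformly.
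\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By Schauder's fixed point theorem there is $F\in\mathcal K$ with $TF=F$. The surface $\Sigma=\partial\Omega_F$ satisfies \eqref{EL}.

Locally $\Sigma$ is the graph of a $W^{2,\infty}$ function that solves a prescribed mean curvature equation with H\"older continuous right-hand side. Hence $\Sigma$ is $C^{2,\alpha}$. If $\Sigma$ is $C^{m,\alpha}$, then $|\nabla h|^2$ is $C^{m-1,\alpha}$ on $\Sigma$, so $\Sigma$ is $C^{m+1,\alpha}$ by \eqref{EL}. Thus $\Sigma$ is smooth and $\Omega_F$ solves \eqref{p}.

Property (i) is Lemma \ref{geo}(a) with $\delta=C_*\tau$. Property (ii) follows from \eqref{roots} and \eqref{K}, and (iii) from \eqref{charge}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Put $X=Q^2/(12V)$. Condition \eqref{tau} holds for all large $n$. Dilating the solution of Theorem \ref{t2} to volume $V$, we obtain a solution with charge $Q$.

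Its boundary is a smooth surface of revolution with two poles, so the domain is diffeomorphic to a ball. It is not a round ball, so its axis is unique. The number $n$ of local maxima of its profile is therefore invariant under congruences. Different values of $n$ give non-congruent solutions.
\end{proof}

\section{Further expansion of the necks}\label{s6}

We now prove Theorem \ref{t3}. Let $D=D(c_j)\to\infty$, so that also $n\to\infty$. We first show that on all scales between $1$ and $D$ the charge near $c_j$ has asymptotically constant density $\theta_j$.

\begin{lemma}\label{density}
Let $\phi\in C_c^\infty(-4,4)$ and $2\le S\le D/16$. Then
\[
\frac1{S\theta_j}\int\phi\Big(\frac{x_3-c_j}S\Big)\,d\qq(x)=\int\phi+O\Big(\frac1{\log S}\Big),
\]
with a constant depending only on $\phi$.
\end{lemma}

\begin{proof}
For $|z-c_j|\le4S$ we have $\theta(z)=\theta_j(1+O(1/\log D))$ and $S\le D(z)/2$. So \eqref{near}, \eqref{far} and Lemma \ref{int}(d) give
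\begin{equation}\label{log}
v(r,z)=2\theta_j\log^+r+O(\theta_j)\qquad(r\le S,\ |z-c_j|\le4S).
\end{equation}
Let $\phi_S(z)=\phi((z-c_j)/S)$ and $\psi(r)=\min\{\log S,\log^+(S/r)\}$. Test the equation $\Delta v=4\pi\qq$ with $\phi_S\psi$. Since $\Sigma\subset\{r\le1\}$, we obtain
\[
4\pi\log S\int\phi_S\,d\qq=2\pi\int\phi_S(z)\big(v(S,z)-v(1,z)\big)\,dz+\int_{\R^3}v\,\phi_S''\,\psi\,dx .
\]
By \eqref{log}, the first term on the right is $4\pi\theta_jS\log S\int\phi+O(\theta_jS)$. In the second term the main part of \eqref{log} does not depend on $z$ and integrates to zero. The remainder is $O(\theta_jS)$, because $\int|\phi_S''|\,dz=O(1/S)$ and $\int_0^S\psi\,r\,dr\le S^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
We split the integral $G(c_j)$ according to the size of $y_3-x_3$. Consider the pairs with $S\le y_3-x_3<2S$, where $2\le S\le D/16$. On them the kernel equals $(y_3-x_3)^{-2}(1+O(S^{-2}))$.

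Project $\qq$ to the axis, rescale by $S$ about $c_j$, and divide by $S\theta_j$. By Lemma \ref{density}, these measures converge weakly to Lebesgue measure on $(-4,4)$ along any sequence of necklaces and scales with $S\to\infty$ and $S\le D/16$. Their products converge too. Also
\[
\iint_{\xi<0<\xi',\ 1\le\xi'-\xi<2}\frac{d\xi\,d\xi'}{(\xi'-\xi)^2}=\log2 ,
\]
and the boundary of this domain of integration has measure zero. So these pairs contribute $\theta_j^2(\log2+\varepsilon_S)$, where $\varepsilon_S\to0$ uniformly as $S\to\infty$.

Fix a large $S_0$ and sum over $S=2^mS_0\le D/16$. By the proof of \eqref{sum}, the pairs with $y_3-x_3<S_0$ contribute at most $C(S_0)\theta_j^2$. By \eqref{tail}, the pairs with $y_3-x_3\ge D/16$ contribute $O(\omega(c_j)/L)$. Both quantities are $o(1/L)$. Letting first $D\to\infty$ and then $S_0\to\infty$, we find
\[
G(c_j)=(1+o(1))\,\theta_j^2\log D+o(1/L)=\frac{1+o(1)}{4L}.
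\]
By \eqref{lip} the same holds for $G(z_j)$. Since $F=TF$,
\[
a_j-a_j^2=F(2j)=(1+o(1))\,\frac{\mu_F}L .
\]
As $\tau\to0$, Theorem \ref{t2}(i),(ii) gives $|\Omega|=(\frac{4\pi}3+o(1))n$, $\Lambda=(2+o(1))n$ and $a_j\to0$. Moreover $L=(1+o(1))\log n$. By \eqref{cap} and \eqref{T}, $\mu_F=(2+o(1))XL^2/n$. Therefore $a_j=(2+o(1))\tau$.
\end{proof}

\section{Appendix: Proof of Lemma \ref{int}}

By symmetry assume $z\le\Lambda/2$, so that $D(z)=z$. Write $\omega_0=\omega(z)$ and $K_R(t)=(R^2+t^2)^{-1/2}$. If $|y-z|\le z/2$, then $\ell(y)=\ell(z)+O(1)$, and so
\begin{equation}\label{loc}
\omega(y)=\omega_0+O(\omega_0^3).
\end{equation}

\emph{Proof of (a).} We divide $[0,\Lambda]$ into four parts.

On $[0,z/2]$ the kernel is at most $C/(1+z)$. By \eqref{mean} this part contributes $O(\omega_0)$ to both $P_1$ and $P_3$.

On $[\max\{3z/2,\Lambda/2\},\Lambda]$ the kernel is at most $C/\Lambda$. By \eqref{mean} this part contributes $O(L^{-1/2})=O(\omega_0)$ to both.

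On $[z/2,3z/2]$ the kernel has integral $2\arsinh(z/2)=2\ell(z)+O(1)$. By \eqref{loc} this part contributes $2\sqrt{\ell(z)}+O(\omega_0)$ to $P_1$, and $O(\omega_0)$ to $P_3$.

There remains the interval $[3z/2,\Lambda/2]$. If it is empty, then $\sqrt{\ell(z)}=\sqrt L+O(\omega_0)$ and the estimate of $P_1$ is complete. Otherwise, on this interval $\omega\le\omega_0$ and
\[
K_1(y-z)=\frac1{e+y}+O\Big(\frac{1+z}{(1+y)^2}\Big).
\]
The error term contributes $O(\omega_0)$. The main term contributes to $P_1$
\[
\int_{3z/2}^{\Lambda/2}\frac{dy}{(e+y)\sqrt{\log(e+y)}}=2\sqrt L-2\sqrt{\ell(z)}+O(\omega_0),
\]
and it contributes at most $2\omega_0$ to $P_3$.

Adding the four parts gives the expansion of $P_1$ and the upper bound for $P_3$. For the lower bound, integrate over $[z,z+\max\{z,1\}]\subset[0,\Lambda]$. There $\omega\ge c\omega_0$, and the kernel has integral at least $c\ell(z)$. Hence $P_3\ge c\omega_0$.

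\emph{Proof of (b).} The region $|y-z|\le z/2$ contributes $O(\omega_0)$ by \eqref{loc}. Its complement contributes at most $C/(1+z)\le C\omega_0$.

\emph{Proof of (c).} We have $K_1\ge K_R$. On $[z,z+R]\subset[0,\Lambda]$,
\[
\ell(y)\le\ell(z)+\log(1+R)\le\ell(z)\big(1+\log(1+R)\big).
\]
Moreover $\int_0^R(K_1-K_R)=\arsinh R-\arsinh1\ge\log R-1$. The claim follows.

\emph{Proof of (d).} Since $1\le R\le z/2$,
\[
\int_{|t|\le z/2}(K_1-K_R)\,dt=2\arsinh\frac z2-2\arsinh\frac z{2R}=2\log R+O(1).
\]
By \eqref{loc} and $\omega_0^2\log R\le1$, the region $|y-z|\le z/2$ contributes $(2\log R+O(1))\omega_0$. For $|t|>z/2$ we have $0\le K_1-K_R\le z^2/|t|^3$. By \eqref{slow}, this region contributes at most $C\omega_0+C/\sqrt z\le C\omega_0$. \qed

\end{document}
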